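\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tdiv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Strictly nef divisors over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Following questions of Keel, Langer and Moriwaki, we study nef divisors on varieties over $\Fp$, for $p$ odd. We construct a smooth projective rational surface with a nef line bundle no power of which has a nonzero section. By contracting curves we obtain a normal projective surface with a line bundle of self-intersection zero and of positive degree on every curve. We deduce that in every dimension $\geq 3$ there is a smooth projective variety over $\Fp$ with a line bundle that is positive on all curves but is not ample. Keel's question for smooth surfaces remains open.
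\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that over $\Fp$ a nef class of self-intersection zero need not be represented by a divisor, and need not be orthogonal to any curve.

Totaro \cite{To1}, Pereira \cite{Pe}, and Bogomolov, Pirutka and Silberstein \cite{BPS} proved that sufficiently many disjoint divisors on a projective variety lie in the fibers of a map to a curve. On a surface the argument has two steps. The Hodge index theorem produces a nonzero nef class $L$ with $L^2=0$, and the disjoint effective divisors proportional to $L$ then produce the fibration. Over $\Fp$ two such divisors are enough, because numerically trivial line bundles are torsion. Totaro \cite[Theorem 6.1]{To2} showed that one is not enough. The remaining question is whether there can be none.

Over $\mathbb{C}$ this happens in Mumford's example \cite[Example I.10.6]{Ha}, whose analogue over $\Fp$ fails \cite{BS}. Moriwaki \cite[Question 0.2]{Mo} asked whether over $\Fp$ every pseudo-effective $\QQ$-Cartier divisor is $\QQ$-linearly equivalent to an effective one. He proved this for abelian varieties and for projective bundles over curves. For surfaces see also \cite[Conjectures 1.7--1.9]{La2}. The answer is negative already for smooth rational surfaces.

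\begin{thm}\label{nef}
For every odd prime $p$ there is a smooth projective rational surface over $\Fp$ with a nef line bundle that is not numerically equivalent to any effective $\QQ$-divisor. In particular, no positive power of this line bundle has a nonzero section.
\end{thm}

A line bundle is \emph{strictly nef} if it has positive degree on every curve. Keel \cite[Question 0.9]{Ke2} asked whether a strictly nef line bundle on a smooth projective surface over $\Fp$ is ample. In other words, can the condition $L^2>0$ be dropped from the Nakai--Moishezon criterion over this field? For normal surfaces it cannot.

\begin{thm}\label{normal}
For every odd prime $p$ there is a normal projective rational surface $Y$ over $\Fp$ with a strictly nef line bundle $L_Y$ such that $L_Y^2=0$.
\end{thm}

Langer \cite{La1} pointed out that no strictly nef, non-ample line bundle was known on a smooth projective variety over a finite field, in any dimension. The closest examples are the nef, non-semiample line bundles of Koll\'ar on non-normal surfaces \cite[Section 5]{Ke2} and of Totaro on smooth varieties \cite{To2}. From the construction of $Y$ we deduce:

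\begin{thm}\label{smooth}
For every odd prime $p$ and every $d\geq 3$ there is a smooth projective rational variety of dimension $d$ over $\Fp$ with a line bundle that is strictly nef and big, but not ample.
\end{thm}

The surface $Y$ is singular, so the case of smooth surfaces, which is the form in which Keel asked his question, is not settled here. We also do not treat $p=2$.

The examples come from the recurrence
\[
x_{n+1}\,x_{n-1}^{\,q}=\left(\frac{x_n^2-2ax_n+a}{(x_n-1)^2}\right)^{(q+1)/2},
\]
where $q$ is a power of $p$. This is a Frobenius twist of a map of Quispel, Roberts and Thompson \cite{QRT}. We regularize it by blowing up its confined singularities, as one does for discrete Painlev\'e equations \cite{GRP,Sa}. The result is an endomorphism $\psi$ of degree $q$ that fixes a nonzero \emph{rational} nef class $L$. It resembles the partial Frobenius maps of Hilbert modular surfaces and of Drinfeld's moduli of shtukas \cite{Dr}, where the corresponding class is effective because of the Hasse invariant. We show that our surface has no such invariant. A section of a multiple of $L$ would give an invariant exact differential on a formal curve through each periodic point of $\psi$. This forces an iterative residue to vanish, and we find a periodic point at which it does not.

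\section{A nef divisor without sections}

In this section we prove Theorem \ref{nef}. Throughout, $p$ is odd, $k=\Fp$ and $K=k(x,y)$. Curves are integral, and valuations are trivial on $k$.

\subsection{An inseparable endomorphism}

We identify a prime divisor $\Gamma$ on a normal model of $K$ with the valuation $\ord_\Gamma$. We use two standard facts.

\begin{enumerate}
\item[(a)] Let $V,V'$ be normal projective surfaces with function field $K$. If every prime divisor of $V'$ is a prime divisor of $V$, then $V\dashrightarrow V'$ is a morphism. Indeed, by Zariski's main theorem a point of indeterminacy would be the center of a prime divisor of $V'$.
\item[(b)] Let $e_1,e_2$ be coprime nonzero integers and $e>0$. A valuation $w$ of $k(s,t)$ is $e$ times the monomial valuation of weights $(e_1,e_2)$ in $(s,t)$ if and only if $w(s)=ee_1$, $w(t)=ee_2$, and $s^{e_2}/t^{e_1}$ has residue transcendental over $k$.
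\end{enumerate}

Let $q$ be a power of $p$, and let $a\neq 0,1$ be a square in $\FF_q$. We choose them in \S\ref{orbits}. Put $m=(q+1)/2$ and $\kappa=a-1$, and define
\[
Q(x)=x^2-2ax+a,\qquad h(x)=\frac{Q(x)}{(x-1)^2}=a-\kappa\Big(\frac{x}{x-1}\Big)^2,\qquad H=h^m .
\]
The roots $b,c$ of $Q$ are distinct and different from $0$ and $1$, and $bc=a$. Let $Z=\{1,b,c\}$, and for $z\in Z$ let $l_z=\ord_zH$. Thus $l_1=-(q+1)$ and $l_b=l_c=m$. The map $z\mapsto z^q$ permutes $Z$ and preserves $l_z$. Put $1^*=1$, $b^*=c$ and $c^*=b$. Since $a^m=a$, we have
\begin{equation}\label{ends}
H=a+O(x^2)\ \text{ at }0,\qquad H=1+(1-a)x^{-1}+O(x^{-2})\ \text{ at }\infty .
\end{equation}
Since $m=1/2$ in $k$, the logarithmic derivative of $H$ is
\[
j:=\frac{xH'}{H}=\sum_{z\in Z}\frac{l_z\,x}{x-z}=\frac{\kappa x^2}{(x-1)Q(x)} .
\]

For $z\in Z$ consider two monomial valuations:
\[
E_z:\ \text{weights }(1,l_z)\text{ in }(x-z,\,y);\qquad
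F_z:\ \text{weights }(l_z,q)\text{ in }(x,\,y-z).
\]
These six valuations are centered at six distinct points of $\PP^1\times\PP^1$ outside the torus $\Gm^2$. Let $X\to\PP^1\times\PP^1$ be the weighted blow-up that extracts exactly these six divisors. Then $X$ is a normal projective rational surface with toric singularities, so it is $\QQ$-factorial. Denote by $D_1,D_2,D_3,D_4$ and $P_z$ the strict transforms of
\[
\{x=0\},\quad \{y=0\},\quad \{x=\infty\},\quad \{y=\infty\}\quad\text{and}\quad\{x=z\}.
\]
The prime divisors of $X$ are the $D_i$, the $E_z$, the $F_z$, and the curves that meet $\Gm^2$. Define
\[
\iota(x,y)=\Big(x,\frac{H(x)}{y}\Big),\qquad \rho(x,y)=(y,x^q),\qquad
\psi=\rho\circ\iota=\Big(\frac{H(x)}{y},\,x^q\Big).
\]

\begin{prop}\label{endo}
The involution $\iota$ is an automorphism of $X$. The maps $\rho$ and $\psi$ are finite, purely inseparable endomorphisms of $X$ of degree $q$. Moreover,
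\begin{gather*}
\psi^*E_{z^*}=qF_z,\qquad \psi^*F_{z^q}=P_z,\\
\psi^*D_1=D_4,\qquad\psi^*D_2=qD_1,\qquad \psi^*D_3=D_2,\qquad\psi^*D_4=qD_3 .
\end{gather*}
\end{prop}

\begin{proof}
The map $\iota$ is an automorphism of $\Gm^2\setminus\bigcup P_z$. It fixes the valuations $D_1$ and $D_3$, and it exchanges $D_2$ and $D_4$. By (b) it exchanges $P_z$ and $E_z$.

Consider $F_z$. By \eqref{ends}, the function $H-zz^*$ has order at least $q+1$ along $F_z$. Therefore
\[
\frac{H}{y}-z^*=\frac{H-zz^*}{y}-\frac{z^*(y-z)}{y}
\]
has order $q$, and its leading term is a nonzero constant times $y-z$. By (b), $\iota$ takes $F_z$ to $F_{z^*}$. So $\iota$ permutes the prime divisors of $X$, and it is an automorphism by (a).

The map $\rho$ is a finite bijective endomorphism of $\Gm^2$, so it permutes the curves that meet $\Gm^2$. Write $\Gamma\xrightarrow{e}\Gamma'$ if $\ord_\Gamma\circ\rho^*=e\ord_{\Gamma'}$. From the definitions,
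\[
F_z\xrightarrow{q}E_z\xrightarrow{1}F_{z^q},\qquad
D_1\xrightarrow{q}D_2\xrightarrow{1}D_1,\qquad
D_3\xrightarrow{q}D_4\xrightarrow{1}D_3 .
\]
Hence $\rho$ permutes the prime divisors of $X$. The extension $\rho^*:K\to K$ is purely inseparable of degree $q$, so valuations extend uniquely along it. The normalization of $X$ in this extension therefore has the same prime divisors as $X$, and by (a) it is $X$. This proves the assertion about $\rho$. The formulas follow from $\psi^*=\iota^*\rho^*$.
\end{proof}

\subsection{The Hodge index theorem and the invariant class}

Define a $\QQ$-divisor on $X$ by
\[
L=\sum_{z\in Z}(E_z-F_z)+\alpha(D_1+D_4)+\beta(D_2+D_3),
\]
where
\[
\alpha=\frac{q+2}{q^2-1},\qquad\beta=\frac{2q+1}{q^2-1}.
\]
Put $L'=\iota^*L$.

\begin{prop}\label{eigen}
We have $\psi^*L=L+\tdiv(j)$ and $\psi^*L'\sim_\QQ qL'$. The divisors $L$ and $L'$ are nef, $L^2=L'^2=0$, and $L\cdot L'>0$.
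\end{prop}

\begin{proof}
The formula for $j$ gives
\[
\tdiv(j)=2D_1+D_3+\sum_{z\in Z}\big((q+1)F_z-E_z-P_z\big).
\]
Since $q\beta-\alpha=2$ and $q\alpha-\beta=1$, Proposition \ref{endo} shows that this equals $\psi^*L-L$. Applying $\iota^*$ gives $\rho^*L\sim_\QQ L'$. The description of $\rho$ above gives $\rho^*\rho^*L=qL$. Hence $\psi^*L'\sim_\QQ\iota^*\rho^*\rho^*L=qL'$.

A general curve $\Phi=\{y=\mathrm{const}\}$ is nef, and $L\cdot\Phi=\alpha+\beta>0$. So $L$ and $L'$ are nonzero in $N^1(X)_{\mathbb R}$. The operator $\sigma=q^{-1/2}\psi^*$ is an isometry of this space, and both $\sigma$ and $\sigma^{-1}$ preserve the nef cone. The classes $L$ and $L'$ are eigenvectors of $\sigma$ with eigenvalues $q^{-1/2}$ and $q^{1/2}$. They are therefore isotropic and linearly independent. By the Hodge index theorem they span a hyperbolic plane whose orthogonal complement is negative definite. The powers of $\sigma$ are bounded on this complement.

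Write an ample class as $A=sL+s'L'+R$, with $R$ in the complement. Then $s\neq0$, because $A^2>0$. The nef classes $q^{-n/2}\sigma^{-n}A$ converge to $sL$, so $sL$ is nef. Intersecting with $\Phi$ shows that $s>0$. Thus $L$ and $L'$ are nef, and $L\cdot L'>0$.
\end{proof}

\subsection{Invariant functions}

\begin{df}
An \emph{invariant of weight} $M\in\ZZ$ is a function $S\in K^*$ such that $j^M\psi^*S=S$.
\end{df}

Weights add when invariants are multiplied.

\begin{lemma}\label{section}
If a positive multiple of $L$ has a nonzero section, then there is an invariant of positive weight.
\end{lemma}

\begin{proof}
Suppose that $M>0$, that $ML$ is integral, and that $H^0(X,ML)\neq0$. By Proposition \ref{eigen}, the injective $k$-linear map $S\mapsto j^M\psi^*S$ preserves the finite-dimensional subspace $H^0(X,ML)\subset K$. So it has an eigenvector $S$. The eigenvalue lies in $k^*$ and is thus a root of unity. A power of $S$ is an invariant.
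\end{proof}

\begin{lemma}\label{weights}
There is no invariant of weight $M$ with $0<M<q$.
\end{lemma}

\begin{proof}
Let $S$ be an invariant of weight $M$, and put $s_i=\ord_{D_i}S$. Proposition \ref{endo} gives
\[
s_1=2M+qs_2,\qquad s_2=s_3,\qquad s_3=M+qs_4,\qquad s_4=s_1 .
\]
Hence $(q^2-1)s_1=-(q+2)M$. Multiplying by $q-2$, we see that $q^2-1$ divides $3M$. This is impossible for $0<M<q$, since $3(q-1)<q^2-1$.
\end{proof}

\begin{prop}\label{exact}
If there is an invariant of positive weight, then there is an invariant $S$ of positive weight $M\equiv1\pmod p$ such that $\partial_x^{\,p-1}(S/x)=0$.
\end{prop}

\begin{proof}
Let $\theta=x\partial_x$. Since $\theta(x^q)=0$, the chain rule gives
\begin{equation}\label{chain}
\theta(\psi^*f)=j\,\psi^*(\theta f)\qquad\text{for all }f\in K .
\end{equation}

Let $S$ be an invariant of weight $M>0$, and suppose that $p\mid M$. By \eqref{chain}, the function $\theta S/S$ is zero or is an invariant of weight $1$. So $\partial_xS=0$ by Lemma \ref{weights}. It follows that
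\[
\partial_yS=j^M\,\psi^*(\partial_xS)\,\partial_y(H/y)=0 .
\]
Thus $S$ is a $p$-th power, and its $p$-th root is an invariant of weight $M/p$. We may therefore assume that $p\nmid M$. After replacing $S$ by a power, we may assume that $M\equiv1\pmod p$.

Let $K_0=k(x^p,y)=\ker\theta$. Then $K=K_0\oplus\theta K$, where $\theta K=\bigoplus_{i=1}^{p-1}K_0x^i$. By \eqref{chain}, $\psi^*K_0\subset K_0$. The $K_0$-component of
\[
\frac{x}{x-z}=\frac{x(x-z)^{p-1}}{x^p-z^p}
\]
is $x^p/(x^p-z^p)$, so the $K_0$-component of $j$ is $j^p$. Write $S=S_0+\theta U$ with $S_0\in K_0$. Invariance and \eqref{chain} give
\[
S=j^{M-1}\big(j\,\psi^*S_0+\theta(\psi^*U)\big).
\]
Since $j^{M-1}\in K_0$, taking $K_0$-components gives $S_0=j^{M+p-1}\psi^*S_0$. If $S_0\neq 0$, then $S_0/S$ is an invariant of weight $p-1$, contrary to Lemma \ref{weights}. Hence $S/x=\partial_xU$, and the claim follows from $\partial_x^{\,p}=0$.
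\end{proof}

\subsection{Invariant formal curves}

Let $M\equiv1\pmod p$. We call an $M$-fold differential $f(s)\,ds^{\otimes M}$, with $f\in k((s))$, \emph{exact} if $f$ is a derivative in $k((s))$. This does not depend on the parameter $s$. Indeed, under a change of parameter $f$ transforms as the coefficient of a $1$-form, up to a factor that is a $p$-th power.

For a power series $g=s+g_3s^3+g_4s^4+g_5s^5+\cdots$ with no quadratic term, put
\[
\Delta(g)=g_3g_5-g_4^2-\tfrac32g_3^3 .
\]
If $g_3\neq0$, then $-\Delta(g)/g_3^3$ is \'Ecalle's iterative residue of $g$. See \cite{LR} for this invariant in positive characteristic.

\begin{lemma}\label{local}
Suppose that $g_3\neq0$ and that $g$ preserves a nonzero exact $M$-fold differential, where $M\equiv 1\pmod p$. Then $\Delta(g)=0$.
\end{lemma}

\begin{proof}
Let the differential be $f\,ds^{\otimes M}$ with $f=s^r(1+O(s))$. Then
\[
1=\frac{f(g)\,g'^M}{f}=1+(r+3)g_3s^2+O(s^3),
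\]
so $p\mid r+3$. The form $\eta=s^{-r-3}f\,ds$ is therefore exact. Integrating term by term, we write
\[
\eta=dU,\qquad U=-\tfrac12s^{-2}+\lambda s^{-1}+(\text{a power series}).
\]
Both $g/s$ and $g'$ are of the form $1+O(s^2)$, and $2p\geq6$. Hence
\[
g^*\eta=(g/s)^{-r-3}\,g'^{\,1-M}\,\eta=(1+O(s^6))\,\eta ,
\]
that is, $d(U\circ g-U)=O(s^3)\,ds$. On the other hand,
\[
U\circ g-U=g_3+(g_4-\lambda g_3)s+\big(g_5-\tfrac32g_3^2-\lambda g_4\big)s^2+O(s^3).
\]
Since $p$ is odd, the coefficients of $s$ and $s^2$ vanish. Eliminating $\lambda$ gives $\Delta(g)=0$.
\end{proof}

We call a sequence $x_n\in\FF_q\setminus\{0,1\}$, indexed by $n\in\ZZ/\nu$, an \emph{orbit} if for every $n$
\begin{equation}\label{orbit}
h(x_n)=x_{n-1}x_{n+1},\quad\text{and this is a square in }\FF_q .
\end{equation}
For an orbit we have $H(x_n)=h(x_n)$, so $\psi(x_n,x_{n-1})=(x_{n+1},x_n)$. Also, $j$ is regular and nonzero at $x_n$.

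We construct formal curves through these points that are permuted by $\psi$. Take any series
\[
\gamma_n\in x_{n-1}+(x-x_n)^q\,k[[(x-x_n)^q]],
\]
and put $G_n=H/\gamma_n$. Then $G_n(x_n)=x_{n+1}$ and $xG_n'/G_n=j$. So $G_n$ has a compositional inverse $G_n^{-1}$, and
\[
\gamma_{n+1}=(G_n^{-1})^q
\]
is a series of the same kind at $x_{n+1}$. If two choices of $\gamma_n$ agree to order $r$, then the resulting series $\gamma_{n+1}$ agree to order $qr$. By the contraction principle there is a unique sequence $(\gamma_n)$ of period $\nu$, which we now fix.

Let $\Gamma_n$ be the curve $y=\gamma_n(x)$ in $\Spec k[[x-x_n,y-x_{n-1}]]$. Then $\psi$ maps $\Gamma_n$ isomorphically onto $\Gamma_{n+1}$, by $x\mapsto G_n(x)$. We call the automorphism $g=G_{\nu-1}\circ\dots\circ G_0$ of $\Gamma_0$ the \emph{return map} of the orbit.

\begin{prop}\label{restrict}
If a positive multiple of $L$ has a nonzero section, then the return map of every orbit preserves a nonzero exact $M$-fold differential for some $M\equiv1\pmod p$.
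\end{prop}

\begin{proof}
Take the invariant $S$ given by Lemma \ref{section} and Proposition \ref{exact}. We first show that $S$ has no zero or pole along $\Gamma_n$. We have
\[
\psi^*\big(y-\gamma_{n+1}(x)\big)=\big(x-G_n^{-1}(H(x)/y)\big)^q .
\]
The series inside the parentheses on the right vanishes on $\Gamma_n$, and its $y$-derivative is a unit. So it is a local equation of $\Gamma_n$. Since $j$ is a unit, invariance gives $\ord_{\Gamma_n}S=q\ord_{\Gamma_{n+1}}S$. By periodicity all these orders are zero.

Hence $\Omega_n=S|_{\Gamma_n}\,(dx/x)^{\otimes M}$ is a nonzero $M$-fold differential on $\Gamma_n$. From $xG_n'/G_n=j$ and the invariance of $S$ we get $G_n^*\Omega_{n+1}=\Omega_n$. So $g^*\Omega_0=\Omega_0$.

Since $\gamma_0'=0$, restriction to $\Gamma_0$ commutes with $\partial_x$. The Laurent series $(S/x)|_{\Gamma_0}$ is therefore killed by $\partial_x^{\,p-1}$, which means that it is a derivative. As $x^{1-M}$ is a $p$-th power, $\Omega_0$ is exact.
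\end{proof}

\subsection{A periodic point with nonzero residue}\label{orbits}

To compute the return map, we use the series
\[
R_A(s)=\frac{s+\frac12As^2}{(1+As)^2}
=s-\tfrac32As^2+2A^2s^3-\tfrac52A^3s^4+3A^4s^5+\cdots .
\]
They satisfy
\begin{equation}\label{R}
(1+As)^{-2}=1-2AR_A(s),\qquad R_A(\lambda s)=\lambda R_{\lambda A}(s).
\end{equation}
Put $T_{A,B}=R_A\circ R_B^{-1}$.

\begin{lemma}\label{return}
Let $(x_n)$ be an orbit, and put $\xi_n=x_n/(x_n-1)$. Suppose that elements $\lambda_n\in k^*$, $n\in\ZZ/\nu$, satisfy
\begin{equation}\label{lambda}
\frac{\lambda_{n+1}}{\lambda_n}=\frac{\kappa\,\xi_n^3}{x_{n-1}x_{n+1}^2}.
\end{equation}
Put $A_n=\lambda_n\xi_n$ and $B_n=-\lambda_nx_n$. Then in a suitable parameter $s$ on $\Gamma_0$,
\[
g\equiv T_{A_{\nu-1},B_{\nu-1}}\circ\dots\circ T_{A_0,B_0}\pmod{s^q}.
\]
\end{lemma}

\begin{proof}
On $\Gamma_n$ use the parameter $t_n=1/x_n-1/x$. Then $x=x_n/(1-x_nt_n)$ and $x/(x-1)=\xi_n/(1+\xi_nt_n)$. By \eqref{R},
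\[
x^2=x_n^2+2x_n^3R_{-x_n}(t_n),\qquad h(x)=h(x_n)+2\kappa\xi_n^3R_{\xi_n}(t_n).
\]
Modulo $t_n^q$ we have $h^q\equiv h(x_n)$ and $\gamma_n\equiv x_{n-1}$. Hence
\[
G_n^2=\frac{h^{q+1}}{\gamma_n^2}\equiv\frac{x_{n+1}}{x_{n-1}}\,h .
\]
Viewing $t_{n+1}$ as a function on $\Gamma_n$ by means of $G_n$, we obtain
\[
\lambda_{n+1}^{-1}R_{-x_{n+1}}(t_{n+1})\equiv\lambda_n^{-1}R_{\xi_n}(t_n)=R_{A_n}(t_n/\lambda_n).
\]
Now take $s_n=\lambda_n^{-1}R_{-x_n}(t_n)=R_{B_n}(t_n/\lambda_n)$ as the parameter on $\Gamma_n$. The last congruence says that $s_{n+1}\equiv T_{A_n,B_n}(s_n)\pmod{s_n^q}$.
\end{proof}

\begin{prop}\label{choice}
One can choose $q$, $a$ and an orbit so that, in a suitable parameter, the return map is $g=s+g_3s^3+\cdots$ with $g_3\neq0$ and $\Delta(g)\neq0$.
\end{prop}

\begin{proof}
In both cases below, $a$ and the $x_n$ are rational functions over $\FF_p$ of a parameter $\varepsilon\in k$. Once $\varepsilon$ is chosen, we take $q=q_0^2$, where $\varepsilon\in\FF_{q_0}$. Then $a$ and the $h(x_n)$ are squares in $\FF_q$. Since $q\geq9$, Lemma \ref{return} determines $g$ modulo $s^6$, and the result does not depend on $q$.

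\smallskip
\emph{The case $p=3$.} Take $\varepsilon\notin\FF_3$ and put
\[
\nu=1,\qquad x_0=1+\varepsilon,\qquad a=x_0^3 .
\]
Then $\kappa=\varepsilon^3$ and $\xi_0=x_0/\varepsilon$, so $h(x_0)=x_0^3-\varepsilon x_0^2=x_0^2$. Thus we have an orbit, and \eqref{lambda} holds with $\lambda_0=1$. We get $A=x_0/\varepsilon$ and $B=-x_0$, so $A\neq\pm B$. In characteristic $3$ we have $R_A=s-A^2s^3-A^3s^4+O(s^6)$, and therefore
\[
g=s+(B^2-A^2)s^3+(B^3-A^3)s^4+O(s^6).
\]
Hence $g_3\neq0$ and $\Delta(g)=-(B-A)^6\neq0$.

\smallskip
\emph{The case $p\geq5$.} Put $\nu=3$ and
\begin{gather*}
(\xi_0,\xi_1,\xi_2)=(\varepsilon,\,-2-\varepsilon,\,2),\qquad x_n=\frac{\xi_n}{\xi_n-1},\\
\kappa=\prod_n(\xi_n-1)^{-1},\qquad a=1+\kappa .
\end{gather*}
For all but finitely many $\varepsilon$ we have $\xi_n\neq0,1$ and $a\neq0,1$. Let $\Pi=x_0x_1x_2=\kappa\xi_0\xi_1\xi_2$. Since $\sum\xi_n=0$, we have
\[
\kappa\prod_n(\xi-\xi_n)=\kappa\xi^3+(\Pi-a)\xi-\Pi ,
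\]
where the linear coefficient is found by setting $\xi=1$. Setting $\xi=\xi_n$ gives $\xi_n(a-\kappa\xi_n^2)=\Pi(\xi_n-1)$, that is, $x_nh(x_n)=\Pi$. So \eqref{orbit} holds.

Next take $\lambda_n=\xi_{n-1}/(\xi_nx_n)$. Both sides of \eqref{lambda} then equal $\kappa\xi_n^3x_n/(\Pi x_{n+1})$, and
\[
B_n=-\xi_{n-1}/\xi_n,\qquad A_n-B_n=\xi_{n-1}.
\]

Write $\delta=A-B$. For $i\geq2$, the coefficient of $s^i$ in $T_{A,B}$ is a homogeneous polynomial of degree $i-1$ in $\delta$ and $B$, with coefficients in $\ZZ[1/2]$, and it is divisible by $\delta$. Differentiating \eqref{R} with respect to $A$ gives the part that is linear in $\delta$:
\begin{equation}\label{T}
\begin{aligned}
T_{A,B}&=s+\delta\,\frac{1-3Bs-(1-2Bs)^{3/2}}{B^2}+O(\delta^2)\\
&=s-\delta\big(\tfrac32s^2+\tfrac12Bs^3+\tfrac38B^2s^4+\tfrac38B^3s^5+\cdots\big)+O(\delta^2).
\end{aligned}
\end{equation}
In particular, the quadratic coefficient of $T_{A,B}$ is exactly $-\frac32\delta$. So the quadratic coefficient of $g$ is $-\frac32\sum\xi_n=0$.

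We regard $g_3,g_4,g_5$ as rational functions of $\varepsilon$ and find their poles at $\varepsilon=0$. The elements $A_1,B_1,A_2,B_2$ are regular there. The map $T=T_{A_0,B_0}$ has $\delta=2$ and $B=B_0=-2/\varepsilon$. Modulo $s^6$ we thus have
\[
g=T+r_2T^2+\dots+r_5T^5,
\]
where the $r_l$ are regular at $\varepsilon=0$ and $T^l$ is an ordinary power. The coefficient of $s^i$ in $T$ has degree at most $\max(i-2,0)$ in $B_0$. So for $l\geq2$ and $i\geq3$, the coefficient of $s^i$ in $T^l$ has degree at most $i-3$. By \eqref{T},
\[
g_3=-B_0+O(1),\qquad g_4=-\tfrac34B_0^2+O(B_0),\qquad g_5=-\tfrac34B_0^3+O(B_0^2).
\]
It follows that $\Delta(g)=\frac{3}{16}B_0^4+O(B_0^3)$. Since $p\geq5$, both $g_3$ and $\Delta(g)$ are nonzero rational functions of $\varepsilon$. Hence all but finitely many $\varepsilon\in k$ have the required properties.
\end{proof}

From now on, $q$ and $a$ are as in Proposition \ref{choice}. For instance, when $p=3$ one may take $q=81$ and $a=1-\sqrt{-1}$.

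\begin{proof}[Proof of Theorem \ref{nef}]
By Lemma \ref{local} and Propositions \ref{restrict} and \ref{choice}, no positive multiple of $L$ has a nonzero section. Pull back a Cartier multiple of $L$ to a resolution of $X$. The pullback is nef by Proposition \ref{eigen}, and its positive multiples have no nonzero sections because $X$ is normal. On a smooth projective rational surface, numerical and linear equivalence coincide. So the pullback is not numerically equivalent to an effective $\QQ$-divisor.
\end{proof}

\section{Strictly nef divisors on surfaces and threefolds}

In this section we prove Theorems \ref{normal} and \ref{smooth}. The first step is to contract the curves $D_i$, and to show that the result is a double cover of a toric surface.

\begin{prop}\label{toric}
There is a birational morphism $f:X\to Y$ to a normal projective surface that contracts exactly the curves $D_1,\dots,D_4$. The involution $\iota$ acts on $Y$, and the quotient $\Sigma=Y/\iota$ is a projective toric surface whose fan has three rays.
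\end{prop}

\begin{proof}
Put $u=(x-1)^{q+1}y$ and $v=\iota^*u=Q(x)^m/y$, and let
\[
\tau=u+v-\big(2x^{q+1}-(1+a)x^q-2ax+2a\big).
\]
The fixed field of $\iota$ is $k(x,\tau)$. The affine surface
\[
V=\big\{uv=(x-1)^{q+1}Q(x)^m,\ x\neq0\big\}
\]
is a hypersurface with isolated singularities, so it is normal. It is finite over $\Spec k[x^{\pm1},\tau]$. Away from $x\in Z$ it coincides with $\Gm^2\setminus\bigcup P_z$. Over each $z\in Z$ it consists of two lines. These are $P_z$ and $E_z$: along either of these divisors $u$ and $v$ are regular, and one of them has transcendental residue. So the prime divisors of $V$ are those of $X$ other than the $D_i$ and the $F_z$.

We now restrict the valuations $F_z$ to $k(x,\tau)$, using \eqref{ends} and the identity $u+v=(x-1)^{q+1}(y+H/y)$. Let $z\in\{b,c\}$. Along $F_z$ the functions $x$ and $y-z$ have orders $m$ and $q$. Since $z+z^*=2a$, we have
\[
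u+v=2a(1-x)+(1-z^*/z)(y-z)+(\text{terms of order}>q).
\]
So $\tau$ has leading term $(1-z^*/z)(y-z)$. By (b), both $F_b$ and $F_c$ restrict to the monomial valuation of weights $r_1=(m,q)$ in $(x,\tau)$.

Along $F_1$ the functions $t=1/x$ and $y-1$ have orders $q+1$ and $q$. Up to terms of order $>2q$, we have
\begin{align*}
y+H/y&=2+(1-a)t+(y-1)^2,\\
t^{q+1}(u+v)&=2-(1+a)t+(y-1)^2 .
\end{align*}
So $t^{q+1}\tau$ has leading term $(y-1)^2$. By (b), $F_1$ restricts to twice the monomial valuation of weights $r_2=(-m,-(q^2+1)/2)$.

Since $K$ has degree $2$ over $k(x,\tau)$, the only extensions of $r_1$ to $K$ are $F_b$ and $F_c$, and the only extension of $r_2$ is $F_1$. With $r_0=(0,1)$, we have
\[
r_1+r_2+\tfrac12(q-1)^2r_0=0 .
\]
Hence $r_0,r_1,r_2$ are the rays of the fan of a projective toric surface $\Sigma$ with torus coordinates $(x,\tau)$. Let $Y$ be the normalization of $\Sigma$ in $K$. Its prime divisors are those of $V$ together with the $F_z$. These are the prime divisors of $X$ other than the $D_i$, and (a) gives the morphism $f$.
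\end{proof}

We will use the following theorem of Keel \cite[Corollary 0.3]{Ke1}: a nef and big line bundle on a projective surface over $\Fp$ is semiample.

\begin{proof}[Proof of Theorem \ref{normal}]
We first descend $L$ to $Y$. By Propositions \ref{endo} and \ref{eigen}, we have $(\psi^4)^*D_i=q^2D_i$ and $(\psi^4)^*L\equiv L$. So $q^4L\cdot D_i=q^2L\cdot D_i$, and $L\cdot D_i=0$.

Let $A$ be an ample Cartier divisor on $Y$, and choose $r>0$ such that $rL$ is Cartier. Then $f^*A+rL$ is nef and big, and the only curves on which it has degree zero are the $D_i$. By Keel's theorem it is semiample. The associated contraction contracts the same curves as $f$, so it is $f$. Hence a positive multiple of $L$ is linearly equivalent to $f^*L_Y$ for some Cartier divisor $L_Y$ on $Y$. This divisor is nef, and $L_Y^2=0$.

Let $\pi:Y\to\Sigma$ be the quotient map. The divisor $L_Y+\iota^*L_Y=\pi^*\pi_*L_Y$ is nef and numerically nontrivial. The surface $\Sigma$ is $\QQ$-factorial of Picard number one, and $\pi$ is finite. So $L_Y+\iota^*L_Y$ is ample, and
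\begin{equation}\label{sum}
(L+L')\cdot C>0\quad\text{for every curve $C\subset X$ other than the $D_i$.}
\end{equation}

Let $\mathcal{C}$ be the set of curves $C\subset X$ with $L\cdot C=0$. Any nonzero effective divisor $D$ supported on curves of $\mathcal C$ has $D^2<0$. Otherwise, by the Hodge index theorem, $D$ would be numerically a positive multiple of $L$, which we excluded in the proof of Theorem \ref{nef}. It follows that the curves of $\mathcal C$ are linearly independent in $N^1(X)$. Indeed, a relation $D_+\equiv D_-$ between effective divisors without common components gives $D_\pm^2=D_+\cdot D_-\geq0$. In particular, $\mathcal C$ is finite.

The map $\psi$ is bijective and $\psi^*L\equiv L$, so $\psi$ permutes $\mathcal C$. For $C\in\mathcal C$ we therefore have $(\psi^n)^*C=eC$ for some $n,e>0$. Since $C^2\neq0$, we get $e^2=q^n$, so $e>1$. Now
\[
q^n\,L'\cdot C=(\psi^n)^*L'\cdot(\psi^n)^*C=q^ne\,L'\cdot C ,
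\]
so $L'\cdot C=0$. By \eqref{sum}, $C$ is one of the $D_i$. Thus $L_Y$ is strictly nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The lattice map $\ZZ^2\to\ZZ^2$ that sends the standard basis to $r_1,r_2$ takes the fan of $\PP^2$ onto that of $\Sigma$. It defines a finite surjective morphism $\PP^2\to\Sigma$. Let $Y_1$ be the normalization of an irreducible component of $Y\times_\Sigma\PP^2$ that dominates $\PP^2$. Let $L_1$ be the pullback of $L_Y$ to $Y_1$. It is strictly nef and $L_1^2=0$, so $Y_1\not\simeq\PP^2$. Hence the finite morphism $\varphi:Y_1\to\PP^2$ has degree $2$. It is flat because $Y_1$ is Cohen--Macaulay.

Let $W=\PP(\varphi_*L_1)$ be the bundle of rank one quotients of $\varphi_*L_1$, and let $\Theta$ be its tautological class. The surjection $\varphi^*\varphi_*L_1\to L_1$ defines a morphism $Y_1\to W$ under which $\Theta$ pulls back to $L_1$. This morphism is a closed immersion: locally on $\PP^2$, the sheaf $L_1$ is trivial and $\varphi_*\mathcal O_{Y_1}$ has a basis of the form $1,\omega$. So $Y_1$ is a normal divisor in the smooth rational threefold $W$.

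Choose a very ample divisor $A$ on $W$ such that $\Theta+A-Y_1$ is ample. Since $Y_1$ has only finitely many singular points, a general member of $|A|$ meets it in a smooth curve $B$ contained in its smooth locus. Let $\mu:\widetilde W\to W$ be the blow-up of $B$, with exceptional divisor $E$. The strict transform $\widetilde Y\sim\mu^*Y_1-E$ is isomorphic to $Y_1$, and $E|_{\widetilde Y}=B$. Put
\[
\widetilde L=\mu^*(\Theta+A)-E\ \sim\ \mu^*(\Theta+A-Y_1)+\widetilde Y .
\]
Then $\widetilde L|_{\widetilde Y}\sim L_1$, and the second expression shows that $\widetilde L$ is big.

Let $C\subset\widetilde W$ be a curve. If $C\subset\widetilde Y$, then $\widetilde L\cdot C>0$ because $L_1$ is strictly nef. If $\mu$ contracts $C$, then $\widetilde L\cdot C=1$. In the remaining case $\widetilde Y\cdot C\geq0$ and $\mu^*(\Theta+A-Y_1)\cdot C>0$, so again $\widetilde L\cdot C>0$. Thus $\widetilde L$ is strictly nef. It is not ample, since $\widetilde L^2\cdot\widetilde Y=L_1^2=0$.

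For $d>3$, take $\widetilde W\times\PP^{d-3}$ with the line bundle $\widetilde L\boxtimes\mathcal O(1)$.
\end{proof}

\begin{rem}
The curves $D_1,\dots,D_4$ form a cycle, so their image is a singular point of $Y$. They are the only curves on $X$ orthogonal to $L$, but they cannot be removed by passing to another smooth model. We do not know the answers to the following questions.
\begin{enumerate}
\item Is there a \emph{smooth} projective surface over $\Fp$ with a strictly nef line bundle that is not ample? This is Keel's original question.
\item Is there a smooth projective surface over $\Fp$ with a purely inseparable endomorphism of degree $>1$ that fixes a nonzero rational nef class orthogonal to no curve? Such a surface would answer (1).
\item Do Theorems \ref{nef}, \ref{normal} and \ref{smooth} hold in characteristic $2$?
\end{enumerate}
\end{rem}

\end{document}
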